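# Ties, stresses, and lattices: convex polyhedra of bounded degree on a quasi-polynomial grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 3-connected planar map with $n$ vertices and bounded vertex and face degrees is realized by a convex polytope with integer coordinates of size $2^{O(\log^4 n)}$. The best bound previously published for this class is exponential. As a consequence, every bounded-degree polyhedral mesh with spherical topology has a convex geometry, with exactly planar faces, in a fixed-point format of polylogarithmic precision.

The proof makes the planarity of faces a linear condition, and creates slack in the resulting system by drawing many edges in parallel planes. Schnyder woods provide a well-conditioned real solution. A rigidity argument and the recurrence of limits of planar graphs then show that an integer solution lies nearby.

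## 1. Introduction

By Steinitz's theorem, the graphs of convex 3-polytopes are exactly the 3-connected planar graphs, and the vertices can be placed at integer points. Ziegler [1995, Problem 4.16] asked how large these integers have to be. Onn and Sturmfels [1994] and Richter-Gebert [1996] improved the doubly exponential bound implicit in the original proof. The best published bound is $2^{O(n)}$ [Ribó Mor et al. 2011; Buchin and Schulz 2010], whereas the known lower bounds are polynomial.

### 1.1 Graphs, polytopes and grids

Our main result replaces the exponential bound by a quasi-polynomial one whenever the degrees are bounded.

**Theorem 1.1.** *For every $\Delta$ there is a constant $C$ with the following property. Every 3-connected planar map with $n$ vertices, whose vertices and faces have degree at most $\Delta$, is realized by a convex polytope whose vertex coordinates are integers of absolute value at most $2^{C\log^4 n}$.*

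Polynomial grids are known for stacked polytopes [Demaine and Schulz 2017] and their duals [Igamberdiev and Schulz 2016], and subexponential grids for triangulations of small shedding diameter [Pak and Wilson 2013]. All these polytopes are simplicial or simple, so that either their vertices or their face planes can be perturbed freely. Theorem 1.1 makes no such assumption. It applies for instance to quadrangulations, whose $n$ vertices must satisfy $n-2$ cubic equations exactly.

The theorem falls short of a full answer to Ziegler's question in two respects: the bound is not polynomial, and the proof needs bounded degrees.

### 1.2 Linearization and rounding

A point $(x,y,z)$ lies on a plane $(a,b,c)$ when $z=ax+by+c$. If we fix $x$ for each vertex and $b$ for each face, all these equations become linear. The system has about as many equations as unknowns, so its solutions typically have exponential denominators. However, each edge contained in a plane $x=\text{const}$ makes one equation redundant. We construct realizations in which such edges, or triangular faces, occur throughout the map, and we show that this slack suffices for rounding.

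Several ingredients come from earlier work.

- As in the exponential bounds, we lift a barycentric drawing [Tutte 1963] by the Maxwell–Cremona correspondence.
- Prescribing $x$ by means of a flow is due to Chrobak et al. [1996].
- Balanced recursion is used by Demaine and Schulz [2017], and decompositions into tripods by Dujmović et al. [2020].
- The linear system is that of bipartite rigidity [Kalai et al. 2016]. Differentiating a generic stress is an idea from global rigidity [Connelly 2005].

### 1.3 Mesh encoding

Fusy, Poulalhon and Schaeffer [2008] encode the combinatorial part of a spherical mesh at the optimal rate of two bits per edge. Theorem 1.1 concerns the geometric part: it bounds the precision needed to give the mesh a convex shape with flat faces. We use two of the structures that underlie their code, the angular map and Schnyder woods.

### 1.4 Outline of the paper

Section 2 contains the definitions. Section 3 derives Theorem 1.1 from two auxiliary theorems, one geometric and one arithmetic, and Section 4 gives the application to coding. The geometric theorem is proved in Section 5. The arithmetic theorem requires a study of generic stresses (Section 6) and is proved in Section 7.

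## 2. Definitions

Throughout, $G$ is a map as in Theorem 1.1. The letters $c$ and $C$ denote positive constants that depend only on $\Delta$ and may change from line to line. We may assume that $n$ is large.

### 2.1 Planar maps

The *elements* of $G$ are its vertices and faces. The *angular map* $Q$ is the bipartite map that joins each vertex to its incident faces. It is a quadrangulation whose faces correspond to the edges of $G$, and each of its 4-cycles bounds a face. Unless otherwise stated, distances are measured in $Q$.

A *hexagon* is a 6-cycle of $Q$. Three vertices that disconnect a 3-connected planar map leave exactly two components, which are separated by a hexagon through these vertices.

Let $\Gamma$ be a connected subgraph of $Q$ with at least five elements. Its faces of length 4 are faces of $Q$. Its *excess* is $\operatorname{exc}(\Gamma)=\sum_\varphi(|\varphi|/2-2)$, the sum being over its faces. Euler's relation reads
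$$2|V(\Gamma)|-|E(\Gamma)|=4+\operatorname{exc}(\Gamma).\tag{1}$$

A *frame* is a subdivision of a simple 3-connected planar map. Its *links* are the paths that replace the edges. A map with at least four faces, all bounded by cycles, is a frame if and only if any two face boundaries have empty or connected intersection.

We assume that $G$ has a vertex $o$ of degree 3. Otherwise $G$ has a triangular face; we add a vertex $o$ joined to its three corners, and discard $o$ from the final realization. Let $s_1,s_2,s_3$ be the neighbours of $o$. The three faces at $o$ are *outer*. In $G-o$ they leave three *outer paths* between the $s_i$. The remaining faces, and the vertices and edges of $G-o$ not on these paths, are *inner*.

### 2.2 Realizations

Give each vertex $v$ a point $(x_v,y_v,z_v)$ and each face $f$ a plane $z=a_fx+b_fy+c_f$. These data *realize* $G$ if each plane contains the points of its face and has all other points strictly on one side. The convex hull of the points is then a polytope with map $G$.

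A realization is *$N$-robust* if all its entries are at most $N$ in absolute value, and the following quantities are at least $1/N$:

- the vertical distance from each point to each non-incident plane;
- the projected area of each inner triangular face;
- the absolute determinant of the three vectors $(a_f,b_f,1)$ of the outer faces.

### 2.3 Ties and the incidence system

Let $Q^\circ$ be obtained from $Q$ by deleting $o$ and the inner triangular faces. The *parameter* of an element is $\xi_v=x_v$ for a vertex and $\xi_f=b_f$ for a face. Put
$$U_v(b)=z_v-y_vb,\qquad U_f(x)=a_fx+c_f.$$
For fixed parameters, the *incidence system* consists of the linear equations
$$U_v(b_f)=U_f(x_v),\qquad vf\text{ an edge of }Q^\circ,\tag{2}$$
in the unknowns $y,z,a,c$.

We shall designate some disjoint 4-cycles $vfv'f'$ of $Q^\circ$ as *ties*, and give the same name to the corresponding edges $vv'$ of $G$. At a tie the parameters are required to satisfy $x_v=x_{v'}$ and $b_f=b_{f'}$. The four equations of the tie then have rank 3: they say that four affine functions take a common value.

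An *atom* is a tie, or an element of $Q^\circ$ that belongs to no tie. A *row* is an edge of $Q^\circ$ that belongs to no tie. Atoms and rows form a planar graph of bounded degree.

A set of ties is *admissible* if it has the following properties.

- **(T1)** No edge of $Q$ joins two different ties.
- **(T2)** Every connected subgraph $\Gamma$ of $Q^\circ$ with at least five elements has at most $C(1+\operatorname{exc}(\Gamma)+t(\Gamma))$ elements. Here $t(\Gamma)$ counts the ties contained in $\Gamma$ together with all their incident edges.
- **(T3)** For some choice of parameters, every edge $e=uv$ of $G-o$ other than a tie has a well-defined, positive *conductance*
$$\omega_e=\frac{b_f-b_g}{x_v-x_u},\tag{3}$$
where $f$ is on the left and $g$ on the right of $u\to v$.

A *box* is obtained by letting each independent parameter range over $n$ consecutive integers.

## 3. From real to integer realizations

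The proofs of the next two theorems are postponed to Sections 5 and 7.

**Theorem 3.1.** *There are an admissible set of ties, a box, and a number $N=2^{O(\log^3n)}$, such that every point of the box is the parameter vector of an $N$-robust realization of $G$.*

**Theorem 3.2.** *Fix an admissible set of ties and a box whose parameters are bounded in absolute value by $N$, where $n\le N\le 2^{\sqrt n}$. For some point of the box, every real solution of (2) lies within distance $N^{C\log n}$ of an integer solution.*

*Proof of Theorem 1.1.* Apply Theorem 3.2 to the box of Theorem 3.1, and take the robust realization with the resulting parameters. Multiply its unknowns by an integer $T$, round to an integer solution of (2), and divide by $T$. For a suitable $T=N^{O(\log n)}$, every unknown moves by at most $N^{-100}$.

Define the plane of each inner triangular face by its three vertices, and define $o$ as the intersection of the outer planes. All incidences now hold exactly, and by robustness all strict inequalities persist.

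Every vertex except $o$ lies in $T^{-1}\mathbb Z^3$. By Cramer's rule, the coordinates of $o$ have a common denominator of size $N^{O(\log n)}$. Clearing these two denominators gives integer coordinates of size $N^{O(\log n)}=2^{O(\log^4n)}$. ∎

## 4. Application: coding convex meshes

**Corollary 4.1.** *A 3-connected planar mesh with $n$ vertices, $m$ edges, and bounded vertex and face degrees can be stored together with a convex geometry using $(2+o(1))m$ bits for the connectivity and $O(\log^4n)$ bits per coordinate. All coordinates use the same fixed-point scale, and all faces are exactly planar.*

*Proof.* Encode the map by the algorithm of Fusy et al. [2008]. Then list the coordinates given by Theorem 1.1 in the order in which the decoder produces the vertices. ∎

## 5. Proof of Theorem 3.1

We first remove small pieces of $G$. Each piece will later be reinserted so as to contain a tie.

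### 5.1 Removals

We maintain a frame $H\subseteq G$, initially $G$ itself. The *obstacles* are $o$, the triangular faces of $G$, and the sites of earlier removals. An element is *ordinary* if its distance to every obstacle exceeds 100. There are two kinds of removal, each having an ordinary vertex $v$ as its *site*.

- A *vertex removal* deletes $v$. The *feet* of $v$ are its neighbours.
- A *rung removal* deletes some edges within distance 20 of $v$. The *feet* of an edge are its ends. Three links of the new frame must admit directions such that any two of them are joined, at interior vertices, by a deleted edge lying on the left of one and on the right of the other.

A removal is allowed if the result is a frame and no deleted vertex or edge has all its feet on one link. For a vertex removal, the second condition follows from 3-connectivity. Later removals are far away and do not affect these conditions.

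Perform removals until none is allowed. Let $\bar H$ be the 3-connected map that the final frame $H$ subdivides. Near an ordinary element, $\bar H$ coincides with $G$.

**Lemma 5.1.** *Every ordinary vertex lies on a hexagon that has a non-ordinary element on each side.*

*Proof.* We work in $\bar H$ and write $\mathcal N(I)$ for the set of neighbours of $I$ outside $I$. A *fragment* is a set $I$ of at least two vertices with $|\mathcal N(I)|=3$ and $o\notin I\cup\mathcal N(I)$. Fragments are connected.

*Small fragments.* We claim that a fragment with at most three vertices meets a triangular face. It suffices to find a 3-cycle with at least two vertices in $I$, since such a cycle encloses at most one vertex. If $|I|=2$, the two vertices have a common neighbour. If $I$ is a path $uu'u''$ and no such cycle exists, then $u$ and $u''$ are adjacent to the same two vertices of $\mathcal N(I)$, and $u'$ is adjacent to the third. Together with the component of $o$ this gives a $K_{3,3}$ minor, which proves the claim.

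*Ordinary vertices border large fragments.* Let $v$ be ordinary. Since $\bar H-v$ is 2-connected but is not a frame, it is the union of two subgraphs, neither a path, that share only two vertices $p,q$. The set $\{v,p,q\}$ is separating, so $p$ and $q$ are close to $v$ and differ from $o$. Let $I$ be the interior of the part that avoids $o$. If $|I|=1$, this part bounds a triangular face. As there is no triangular face near $v$, the set $I$ is a fragment with $|I|\ge4$ and $v\in\mathcal N(I)$.

It remains to show that every fragment contains a non-ordinary vertex, for then a hexagon through $\mathcal N(I)$ separates this vertex from $o$. Suppose that a minimal fragment $I$ consists of ordinary vertices. Then $|I|\ge4$. Choose a fragment $I'$ with $|I'|\ge4$ such that $\mathcal N(I')$ meets $I$. Let $J,J'$ be the corresponding components of $o$, and put
$$\alpha=|\mathcal N(I)\cap I'|,\qquad \alpha'=|\mathcal N(I')\cap I|\ge1,\qquad \kappa=|\mathcal N(I)\cap\mathcal N(I')|.$$
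The set $I\cup I'$ has at least three neighbours, so $\alpha+\alpha'+\kappa\le3$. Hence $I\cap I'$ has at most three neighbours, and $|I\cap I'|\le1$ by minimality.

If $\alpha'>\alpha$, then $I'\cap J$ has at most $3+\alpha-\alpha'<3$ neighbours and is empty. This gives $|I'|\le 1+\alpha\le2$. If $\alpha'\le\alpha$, then $\alpha'=1$, and $I\cap J'$ has at most three neighbours, hence at most one vertex. This gives $|I|\le3$. Both conclusions are impossible. ∎

**Lemma 5.2.** *There are no 40 disjoint nested hexagons $h_1,\dots,h_{40}$ such that all elements of the closed annulus between $h_1$ and $h_{40}$ are ordinary.*

*Proof.* Suppose otherwise. By Menger's theorem, $h_1$ and $h_{40}$ are joined by three disjoint paths of $\bar H$, which we call *rails*. Each vertex between $h_5$ and $h_{36}$ lies on a hexagon as in Lemma 5.1. This hexagon stays in the annulus, so it separates $h_1$ from $h_{40}$. The vertex therefore lies on a rail, however the rails are chosen. It follows that the other edges in this zone, the *rungs*, join distinct rails.

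The rails cut the annulus into three strips. Each of the three faces on $h_{20}$ lies in its own strip, and we choose a rung on its boundary. On each rail, take the subpath between the ends of the two chosen rungs that meet it. Delete all rungs incident with these three subpaths.

Each new face is bounded by two rungs and two subpaths of rails. Faces in different strips meet, if at all, in a subpath of their common rail. Faces in the same strip meet in at most a vertex or a rung. So the result is a frame. The three subpaths lie in the interiors of three links, which we direct from $h_1$ to $h_{40}$. This is an allowed rung removal, a contradiction. ∎

### 5.2 Density of the ties

In Section 5.4 we choose one deleted edge of each removal as a tie. Any such choice satisfies (T1), and the next lemma gives (T2).

**Lemma 5.3.** *Any such choice of ties satisfies (T2).*

*Proof.* Call an element of $\Gamma$ *good* if it is ordinary and all faces of $\Gamma$ around it have length 4. All other elements of $Q$ are *bad*. The neighbours of a good element belong to $\Gamma$.

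Let $\beta$ be the number of bad elements in $\Gamma$. Since $\Gamma$ avoids $o$ and the inner triangles, each of them is within bounded distance of a face of $\Gamma$ of length at least 6, or of a tie counted by $t(\Gamma)$. Hence $\beta\le C(\operatorname{exc}(\Gamma)+t(\Gamma))$.

The degrees are bounded, so we can greedily select at least $c|V(\Gamma)|-C\beta$ disjoint hexagons as in Lemma 5.1, all made of good elements. They cut the sphere into regions that form a tree.

A region that contains a bad element contains one adjacent to a good element, hence one that belongs to $\Gamma$. So at most $\beta$ regions contain bad elements. These include all leaves of the tree, so at most $\beta$ regions have degree 3 or more. The other regions form at most $2\beta$ paths, each of bounded length by Lemma 5.2. There are thus at most $C\beta$ hexagons, and $|V(\Gamma)|\le C\beta$. ∎

### 5.3 Schnyder woods and tripods

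Fix a Schnyder wood of $\bar H-o$ with roots $s_1,s_2,s_3$. We use the following facts [Felsner 2001].

- Each vertex has one outgoing edge in each colour $i\in\{1,2,3\}$, that of colour $i$ at $s_i$ being directed to $o$. These edges occur in clockwise order. Incoming edges of colour $i$ lie in the closed sector between the two outgoing edges of the other colours.
- Following colour $i$ from $v$ gives a path $P_i(v)$ to $s_i$. The three paths meet only at $v$ and delimit three regions, where $R_i(v)$ is opposite to $s_i$. The outer paths are the $P_i(s_j)$.
- Let $r_i(v)$ be the number of faces in $R_i(v)$. If $u$ is interior to $R_i(v)$, then $r_i(u)<r_i(v)$. Along an edge of colour $i$, the value $r_i$ increases strictly and the other two values do not increase.

The last fact has the following consequence.

**(S)** *Let $\{i,j,k\}=\{1,2,3\}$, let $u\in P_j(v)\setminus\{v\}$, and let $u'\in P_k(v)\setminus\{v\}$. Then no path of colour $i$ contains both $u$ and $u'$.*

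Indeed, if $u$ came first, we would have $r_k(u')\le r_k(u)\le r_k(v)<r_k(u')$. The other case is symmetric.

Moreover, a monochromatic path that leaves the interior of $R_i(v)$ never returns. For colour $i$, no outgoing edge of that colour points inward from the two bounding paths. For a colour $j\ne i$, the local rule forces the path to leave at a vertex of $P_j(v)$ or of an outer path, which it then follows.

We define *cells* recursively, starting with the set of inner vertices of $\bar H$. In a cell $I$ of size $m\ge1$, choose a *centre* $v$ that is not among the $\lceil m/3\rceil-1$ largest vertices for any $r_i$. The three *legs* of $v$ are the paths $P_i(v)$, stopped at their first vertex outside $I$. The subcells are the intersections of $I$ with the interiors of the three regions $R_i(v)$.

The legs and subcells cover $I$, and each subcell has size at most $2m/3$. The depth of the recursion is therefore $O(\log n)$. No edge joins two different subcells, so each leg ends on an outer path or on a leg of an ancestor cell. Legs and outer paths are called *segments*.

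Call a vertex *solid* in a subgraph $W\ni o$ if no two other vertices separate it from $o$ in $W$.

**Lemma 5.4.** *Every vertex of $G-o$ is solid in a subgraph of $G$ made of $O(\log n)$ segments and $O(1)$ further edges.*

*Proof.* We first work in $\bar H$. Let $W$ consist of the edges at $o$, the outer paths, and the legs of a family of cells closed under taking ancestors. We claim that if $\{p,q\}$ separates a nonempty set $D$ from $o$ in $W$, then $D\cup\{p,q\}$ lies on one segment.

This is clear when there are no cells. Add the legs of one more centre $v$, and take $D$ maximal. If $D$ contains an old vertex, then by induction $p$, $q$ and the old vertices of $D$ lie on one old segment. By (S), some leg of $v$ ends off this segment, so no new vertex lies in $D$. If $D$ contains no old vertex, then $v\notin D$, because $v$ has three legs. So $D$ is an interval between $p$ and $q$ on a new leg. This proves the claim.

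In particular, centres and roots are solid. Let $v$ be interior to a segment. By (S), it has a neighbour $v'$ off this segment. Take the cells that contain $v$ or $v'$, and add the edge $vv'$. The claim shows that $v$ is solid.

It remains to treat the vertices of $G$ that are not in $\bar H$. Each is near a site. Take all edges of $G$ within distance 30 of that site, together with the subgraphs just found for the vertices of $\bar H$ in this range.

A vertex interior to a link has two paths to the ends of the link. A third path follows a deleted edge, or passes through the deleted vertex, to a foot off the link, and continues to a third vertex of $\bar H$. So this vertex is solid. Finally, a deleted vertex has at least three solid neighbours, and is solid too. ∎

### 5.4 Parameters and ties

*The parameters $x$.* Start with $x_{s_1}<x_{s_2}<x_{s_3}$, and make $x$ strictly monotone along the outer paths. Process the cells from the top down. Place each centre strictly between the smallest and the largest end of its legs, and make $x$ strictly monotone along each leg. Extend $x$ monotonically along all links, keeping all values distinct.

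Directing edges by increasing $x$ gives a plane bipolar orientation of $H-o$. Each of its inner faces is thus bounded by two directed paths.

In a rung removal, two of the three links are oriented both with, or both against, their prescribed directions. The deleted edge between them joins interior points of the two sides of a face. Declare this edge a tie and identify its ends. This operation preserves plane bipolar orientations, so it can be performed for all rung removals in turn. Redefine $x$ by a linear extension of the resulting orientation.

In a vertex removal, the feet have distinct values. Give the deleted vertex the value of a foot that is neither the smallest nor the largest, and declare the corresponding edge a tie. We may take all values in $\{1,\dots,n\}$. The ties are exactly the edges whose ends have equal values.

*Ears.* We partition the inner edges of $G$ into paths, called *ears*, with levels $1,\dots,L$, where $L=O(\log n)$.

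- In a cell of depth $d\ge0$, the two legs that go to the extreme ends form one ear of level $2d+1$. The third leg is an ear of level $2d+2$.
- After all cells, the remaining links of $H$ form one level.
- The next level contains, for each deleted vertex, the path through it between its extreme feet.
- Each remaining edge, including each tie, is an ear of level $L$.

Every inner vertex is interior to exactly one ear. The ends of an ear are outer vertices or are interior to ears of lower level. All ears except the ties are strictly monotone.

*The parameters $b$.* Put $K=n^5$. Extend each monotone ear of level $j$, through ears of lower level, to an increasing path between outer vertices, and send $K^{L-j}$ units of flow along this path. The total flow is conserved at inner vertices. It is therefore the difference $b_f-b_g$ of an integer potential on the inner faces, and it vanishes on ties. All inner conductances (3) are positive. A suitable choice of $b$ on the outer faces makes the others positive too, which proves (T3).

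Multiply $x$ and the inner values of $b$ by $10n$, and add to each independent parameter an arbitrary integer in $[0,n)$. This defines the box, except for the three outer faces. Give the ties conductance 1. At every point of the box, an edge of level $j$ satisfies
$$\frac{K^{L-j}}{2n}\le\omega_e\le 6nK^{L-j}.\tag{4}$$

### 5.5 The plane drawing

Put $y_{s_1}=y_{s_3}=0$ and $y_{s_2}=1$, reflecting the map if necessary, and place the outer paths on the sides of the resulting triangle. Extend $y$ harmonically to the inner vertices, for the conductances $\omega$. By construction $x$ is harmonic there as well. Write $p_v=(x_v,y_v)$.

**Lemma 5.5.** *Any three consecutive vertices of an inner face span a positively oriented triangle of area at least $2^{-C\log^3n}$.*

*Proof.* Consider the spanning forests in which every component contains exactly one outer vertex, its *root*. Choose such a forest $F$ at random, with probability proportional to $\omega(F)=\prod_{e\in F}\omega_e$.

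We use the all-minors matrix-tree theorem [Chaiken 1982; see also Fomin 2001]. It states that a minor of the matrix of harmonic measures equals the expectation of the same minor of the matrix $(\mathbf 1_{\{s\text{ is the root of }u\}})_{u,s}$. By the Cauchy–Binet formula, the signed area of our triangle is the expected signed area of the triangle formed by the roots of its vertices. By planarity, the latter area is never negative.

By Lemma 5.4 and Menger's theorem, our three vertices are joined to $o$ by paths that meet only at $o$ and use edges from $k=O(\log n)$ ears. Stop each path at its first outer vertex, and let $P$ be their union.

The three stopping points do not lie on one outer path. Otherwise the two extreme paths, closed up through the given inner face and an outer face, would separate the middle point from $o$. So these points span an area at least $n^{-C}$, and it suffices to bound $\Pr(P\subseteq F)$ from below.

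Call a forest *regular* if it omits exactly one edge of each ear. Fix a regular forest $F_0$. For $e\notin F_0$, let $\rho_e$ be the sum of the resistances $1/\omega$ along the ear of $e$. The regular forests have total weight
$$\omega(F_0)\prod_{e\notin F_0}\omega_e\rho_e .$$
By the matrix-tree theorem and Hadamard's inequality, all forests have total weight at most
$$\omega(F_0)\prod_{e\notin F_0}(1+\omega_eR_e).$$
Here $R_e$ is the resistance of the path in $F_0$ between the ends of $e$, the outer vertices being identified. This path consists of the rest of the ear and of edges of lower level. Hence (4) gives $1+\omega_eR_e\le\omega_e\rho_e(1+36n^3/K)$, and $F$ is regular with probability at least $1/2$.

A regular forest can be changed into a forest containing $P$ by exchanging at most $k$ edges. Each forest arises in at most $(3n)^{2k}$ ways. Therefore
$$\Pr(P\subseteq F)\ge\frac12\Big(9n^2\,\frac{\max\omega}{\min\omega}\Big)^{-k}\ge2^{-C\log^3n}.\qquad\text{∎}$$

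Tutte's theorem, which holds for arbitrary positive weights [Tutte 1963; Richter-Gebert 1996], applies after any strictly convex perturbation of the boundary. Passing to the limit and using Lemma 5.5, we see that the inner faces are strictly convex polygons that tile the triangle.

### 5.6 Lifting

In this subsection, $\delta$ denotes positive quantities that are at least $2^{-C\log^3n}$. By Lemma 5.5, each face contains a disc of radius $\delta$, and each vertex is at distance at least $\delta$ from every non-incident edge.

Harmonicity of $y$ allows us to define $a$ on the inner faces by
$$a_f-a_g=-\omega_e(y_v-y_u),\tag{5}$$
in the notation of (3). Choose $c$ so that adjacent planes agree along their common edge. This is the Maxwell–Cremona lifting, a convex piecewise linear function.

Let $u$ be a vertex that is not on the inner face $f$. The segment from the centre of the disc in $f$ to $p_u$ leaves $f$ through an inner edge $e$. By similar triangles, $p_u$ lies at distance at least $\delta$ beyond the line of $e$. Convexity and (4) then show that $u$ is at height at least $\delta$ above the plane of $f$.

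At this stage the outer faces are vertical, and we tilt them inward. Give the outer face along $s_1s_3$ the parameter $\Lambda$ and the other two the parameter $-\Lambda$, each with an arbitrary integer offset in $[0,n)$. Define the conductances of the outer edges by (3). Solve again for $y$, now requiring harmonicity at every vertex of $G-o$ except the $s_i$.

After division by $\Lambda$, the new equations are $O(1/(\delta\Lambda))$-perturbations of the equations that keep the outer paths straight. The inverse of the unperturbed system has norm at most $1/\delta$. So for large $\Lambda$ the solution exists and moves by $O(1/(\delta\Lambda))$. Equation (5) again defines planes, now for all faces, and all incidences hold exactly.

The outer planes have equations $z=\Lambda\ell_i(x,y)+O(1/\delta)$. Here $\ell_i$ is affine, vanishes on the $i$-th side of the triangle, is positive inside, and satisfies $|\partial_y\ell_i|=1$.

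Take a sufficiently large integer $\Lambda=2^{O(\log^3n)}$. Then every vertex lies well below each non-incident outer plane, and the three outer planes meet at a point well above all inner planes. Place $o$ at this point. The realization is $N$-robust with $N=2^{O(\log^3n)}$, which proves Theorem 3.1. ∎

## 6. Generic stresses

Fix an admissible set of ties. At each tie, take as unknowns the common value and the four slopes of its affine functions. The system (2) then has one equation for each row. Let $A$ be its matrix.

A function $\lambda$ on the edges of $Q^\circ$ is *balanced* at an element $\sigma$ if
$$\sum_\tau\lambda_{\sigma\tau}\,(1,\xi_\tau)=0.\tag{6}$$
A *stress* is a function on the rows. It is balanced at a tie if it extends to the four edges of the tie so as to be balanced at its four elements. Balance at an atom is equivalent to the vanishing of the entries of $A^{\mathsf T}\lambda$ that belong to this atom.

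In this section the parameters are independent indeterminates, apart from the equalities at ties, and $\Bbbk=\mathbb Q(\xi)$. A *vertex class* is an untied vertex or the pair of vertices of a tie. Face classes are defined in the same way.

### 6.1 Independence

**Lemma 6.1.** *Let $\lambda$ be a function on the edges of $Q^\circ$, with values in an extension of $\Bbbk$. Suppose that $\lambda$ is balanced at every face, and that the left-hand sides of (6) sum to zero over every vertex class. Then $\lambda$ vanishes on all rows. In particular, the rows of $A$ are independent over $\Bbbk$.*

*Proof.* Let $G$ have $m$ edges and $t$ ties. Take the incidence equations of all edges of $Q-o$, and add the equation $y_v=y_{v'}$ for each tie. This gives $2m-3+t$ equations in $2m+2$ unknowns.

Choose parameters as in (T3). Every solution satisfies (5) on the edges that are not ties. So $y$ is harmonic, except at the $s_i$, on the graph obtained from $G-o$ by contracting the ties. A solution is therefore determined by the three values $y_{s_i}$ and by one pair $(a_f,c_f)$. The rank is thus at least $2m-3$ for these parameters, and hence generically. It follows that the only relations among the equations are the $t$ relations supported on the ties.

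Now consider a tie $vfv'f'$. Add a constant to $\lambda_{vf}$ and subtract it from $\lambda_{v'f}$, so that the first component of (6) vanishes at $v$. The face $f$ remains balanced. Once this is done at every tie, $\lambda$ combines the incidence equations into a combination of the equations $y_v=y_{v'}$. This is a relation, so it is supported on the ties. ∎

### 6.2 Stresses have a large boundary

**Proposition 6.2.** *There is a constant $\gamma>0$ with the following property. Let $\Gamma$ be a connected set of rows and $B$ a set of atoms. If some stress over $\Bbbk$ has support exactly $\Gamma$ and is balanced at all atoms outside $B$, then $|B|\ge\gamma|\Gamma|$.*

*Proof.* By Lemma 6.1 the set $B$ is nonempty, so we may assume that $\Gamma$ is large. We show that the equations of $\Gamma$ have many independent solutions, and then that the stress $\lambda$ allows only few.

**Step 1: a lower bound.** Call an element *active* if it meets a row of $\Gamma$. Form a connected subgraph $\Gamma^+$ of $Q^\circ$ from these elements and rows as follows. If two opposite elements of a tie are active, add the whole tie. If exactly two adjacent elements are active, add only the edge between them.

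For the rest of the proof, only the ties wholly contained in $\Gamma^+$ are regarded as ties, and the other edges of $\Gamma^+$ count as rows. This at most doubles $|B|$. The stress extends to $\Gamma^+$ so as to be balanced at all elements outside $B$.

A *motion* is a solution $U$ of the equations (2) on $\Gamma^+$. We count dimensions modulo the motions that vanish on all active elements. Let $t_j$ be the number of ties with $j$ inactive elements. By (1), the space of motions has dimension at least
$$4+\operatorname{exc}(\Gamma^+)+(t_0+t_1+t_2)-(t_1+2t_2).$$

An inactive element has degree 2 in $\Gamma^+$, so the face that it borders outside its tie has length at least 6. Consider only the ties counted by $t_2$. By (T1), a face that contains $j\ge2$ of their inactive elements has length at least $4j$. Hence $\operatorname{exc}(\Gamma^+)\ge2t_2$. By (T2), the dimension is at least
$$4+\tfrac12\operatorname{exc}(\Gamma^+)+t_0\ \ge\ c|\Gamma|.\tag{7}$$

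**Step 2: pieces.** Fix a small $\varepsilon>0$. By the planar separator theorem [Lipton and Tarjan 1980], we can cut at most $\varepsilon|\Gamma|$ rows so as to leave connected *pieces* of at most $r(\varepsilon)$ atoms. The *rim* of a piece is the set of its atoms that meet a cut row.

Call a piece *tame* if it avoids $B$ and at most two of its faces contain atoms of $B$. Disjoint connected subgraphs of the sphere are nested like the nodes of a tree, so at most $C|B|$ pieces are not tame.

For a piece $P$, let $\mathcal M(P)$ be the space of motions that vanish on its rim and outside $P$. We shall prove that
$$\dim\mathcal M(P)\le C\,|\operatorname{rim}(P)|\qquad\text{for every tame piece }P.\tag{8}$$
A motion that vanishes on all rims is a sum of motions from the spaces $\mathcal M(P)$. So (7) and (8) give $c|\Gamma|\le C\varepsilon|\Gamma|+Cr(\varepsilon)|B|$. For small $\varepsilon$ this proves the proposition.

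**Step 3: differentiating the stress.** Let $U\in\mathcal M(P)$. Differentiate the balance equations with respect to the parameter of a vertex class $V$. Pair the result with $(c_f,a_f)$ at each face and with $(-z_v,y_v)$ at each vertex, and sum. The derivatives of $\lambda$ cancel by (2). This computation, and the symmetric one for a face class $F$, leave
$$\sum_{v\in V}\sum_f\lambda_{vf}a_f=0,\qquad \sum_{f\in F}\sum_v\lambda_{vf}y_v=0.\tag{9}$$
These identities remain true after extending the field of scalars.

**Step 4: a change of chart.** Let $q$ be a new indeterminate and let $p\in\Bbbk(q)$. The substitution
$$x\mapsto\frac1{x-p},\quad b\mapsto\frac1{b-q},\quad U\mapsto\frac{U}{(x-p)(b-q)},\quad\lambda_{vf}\mapsto\lambda_{vf}(x_v-p)(b_f-q)$$
preserves (2), (6) and (9). We also allow $p=\infty$, which means that $x$ is unchanged and the factors $x-p$ are omitted.

View the new stress as a flow from vertices to faces. Its total through a face of $P$ that contains no atom of $B$ is zero. There are at most two other faces, and their totals sum to zero. These totals are affine in $p$, so we can choose $p$ to make them vanish.

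If $p=x_v$ for a vertex of $P$, replace $P$ by the components left after deleting the atom of $v$. Their totals still vanish, and this changes both sides of (8) by a bounded amount. From now on we work in the new chart.

In each face of $P$, join all rows that leave $P$ to one new point. In the resulting map $\hat P$, the flow $\lambda$ is conserved at every atom and at every new point. So there are numbers $w_\varphi$, attached to the faces of $\hat P$ other than ties, that jump by $\lambda_e$ across each row $e$.

**Step 5: multiplying a motion by $w$.** For $U\in\mathcal M(P)$ and an edge $e=vf$, define the affine function
$$T_e(x,b)=U_v(b)+U_f(x)-U_v(b_f).$$
By (6), the sum of $\lambda_eT_e$ around $v$ is $(x-x_v)\sum_f\lambda_{vf}a_f$, and a symmetric formula holds around $f$. So by (9), the flow $\lambda_eT_e$ is conserved at every atom of $P$. It vanishes on the rows that leave $P$.

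There are therefore affine functions $L_\varphi(x,b)$, normalized to vanish on one fixed face, that jump by $-\lambda_eT_e$ across each row. For any face $\varphi$ of $\hat P$ at the element concerned, other than a tie, put
$$U'_v(b)=w_\varphi U_v(b)+L_\varphi(x_v,b),\qquad U'_f(x)=w_\varphi U_f(x)+L_\varphi(x,b_f).$$
Since $T_e(x_v,b)=U_v(b)$ and $T_e(x,b_f)=U_f(x)$, these expressions do not depend on $\varphi$. They satisfy (2) on $P$.

Thus $U'$ depends linearly on $U$, and it belongs to $\mathcal M(P)$ under at most $5|\operatorname{rim}(P)|$ linear conditions. On a subspace of codimension $O(|\operatorname{rim}(P)|)$, we can therefore iterate $U\mapsto U'$ within $\mathcal M(P)$ any fixed number of times.

Let $V$ be a vertex class of $P$ off the rim. List its neighbours $f_1,\dots,f_d$ in cyclic order, with slopes $a_i$ and parameters $b_i$. Put $\mu_i=\sum_{v\in V}\lambda_{vf_i}$, and let $w_i$ be the value of $w$ between $f_i$ and $f_{i+1}$. Up to a common sign, $\mu_i=w_i-w_{i-1}$. By construction,
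$$a'_{i+1}-a'_i=w_i(a_{i+1}-a_i).$$
The differences of each iterate sum to zero around $V$. Using $d-1$ iterates, we obtain
$$\sum_iw_i^k(a_{i+1}-a_i)=0\qquad(0\le k<d).$$
By Vandermonde's determinant, the differences $a_{i+1}-a_i$ sum to zero over each level set of $w$.

Suppose that $w_i=w_j$. In the original chart this says that $\sum_{i<l\le j}\mu_l(b_l-q)=0$. As $q$ is transcendental over $\Bbbk$, both coefficients of this polynomial in $q$ vanish. Hence $\sum_{i<l\le j}\mu_lb_l=0$ in either chart. The partial sums of $\mu_lb_l$ are thus constant on the level sets of $w$, and summation by parts yields
$$\sum_i\mu_ia_ib_i=0.\tag{10}$$
At the vertex classes of the rim, we impose (10) as further linear conditions.

**Step 6: conclusion.** By (9) and (10), the function $\lambda_{vf}a_f$, read back in the original chart, satisfies the hypotheses of Lemma 6.1. So $a_f=0$ for every active face. The subspace $\mathcal M_0\subseteq\mathcal M(P)$ with this property therefore has codimension $O(|\operatorname{rim}(P)|)$.

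Let $U\in\mathcal M_0$. We may take $U$ constant on the inactive faces too. Then $xU$ is again a motion, with slopes $c_f$. If $xU\in\mathcal M_0$, then $U$ vanishes on all active faces. By balance, an active vertex of $P$ meets at least two rows of $\Gamma$, whose faces have distinct parameters. So $U$ vanishes on the active vertices as well.

Hence $\mathcal M_0$ embeds in $\mathcal M(P)/\mathcal M_0$, and (8) follows. ∎

**Corollary 6.3.** *Let $\Gamma$ be a connected set of rows and let $|B|<\gamma|\Gamma|$. There are a row $e\in\Gamma$ and a nonzero integer polynomial $D_{\Gamma,B}$, in the parameters of the atoms of $\Gamma$, with the following property. As a linear form in stresses supported on $\Gamma$, the expression $D_{\Gamma,B}\,\lambda_e$ is a $\mathbb Z[\xi]$-linear combination of the balance equations outside $B$.*

*Proof.* Consider the stresses over $\Bbbk$ that are supported on $\Gamma$ and balanced outside $B$. They all vanish on some common row, since otherwise a generic combination would contradict Proposition 6.2. Express this fact linearly and clear denominators. ∎

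## 7. Proof of Theorem 3.2

Corollary 6.3 will let us determine a stress in $O(\log n)$ rounds. Without further care, the number of digits of the denominators would be multiplied by a constant in each round. We prevent this by showing that large prime factors rarely spread. Distances are now measured in the graph of atoms and rows.

### 7.1 Narrow sets

Let $\Gamma\subseteq S$ be sets of edges of a graph. Write $\partial_S\Gamma$ for the set of vertices that meet both $\Gamma$ and $S\setminus\Gamma$. Call $\Gamma$ *narrow in $S$* if it is finite and connected and $|\partial_S\Gamma|<\gamma|\Gamma|$.

Call an edge $e$ *$R$-expanding* if it lies in a connected set $S$ of more than $R$ edges that has no two vertex-disjoint narrow subsets within distance $R$ of $e$.

**Lemma 7.1.** *For each degree bound there is an $R$ such that, in every nonempty finite planar graph obeying this bound, fewer than half of the edges are $R$-expanding.*

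*Proof.* Otherwise take counterexamples with $R\to\infty$, root each at a uniform edge, and pass to a subsequential local limit. By the theorem of Benjamini and Schramm [2001], a distributional limit of uniformly rooted finite planar graphs of bounded degree is almost surely recurrent.

With probability at least $1/2$, the root of the limit is $R$-expanding for every $R$. By compactness, it then lies in an infinite connected subgraph $S$ with no two disjoint narrow subsets. Outside a finite set, every finite connected part of $S$ therefore has a boundary of proportional size. So $S$ is nonamenable, hence transient. This is impossible for a subgraph of a recurrent graph. ∎

Fix this $R$ for the graph of atoms and rows.

The planar separator theorem also provides a constant $r_0$ such that any set $X$ of rows can be partitioned into connected sets $\Gamma$ of at most $r_0$ rows, with $\sum|\partial_X\Gamma|\le\gamma|X|/2$. At least half of the rows of $X$ then lie in narrow parts. Thus:

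**(N)** *Every set $X$ of rows contains at least $|X|/(2r_0)$ disjoint narrow sets of size at most $r_0$.*

### 7.2 Choice of the parameters

For each row $e$, consider the rows within distance $R+r_0$ of $e$. By Lemma 6.1, they have a maximal minor $E_e$ that is a nonzero polynomial. Consider also all the polynomials $D_{\Gamma,B}$ for sets $\Gamma$ of such rows. Up to renaming the variables, these polynomials and the identities of Corollary 6.3 can be chosen from a finite list that depends only on $\Delta$.

**Lemma 7.2.** *There are a constant $p_0$ and a point of the box such that the following holds for every row $e$. None of these polynomials vanishes, and two of the values $D_{\Gamma,B}$ whose sets $\Gamma$ have no common atom have no common prime factor greater than $p_0$.*

*Proof.* Choose the point uniformly at random, and take $p_0$ larger than all coefficients in the list. By the Schwartz–Zippel bound, each polynomial vanishes with probability at most $C/n$. It is divisible by a given prime $p>p_0$ with probability at most $C(1/p+1/n)$.

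Polynomials on disjoint sets of atoms are independent, and a nonzero value has at most $C\log N$ prime factors. So a given pair violates the conclusion with probability at most
$$\sum_{p_0<p\le n}\frac{C}{p^2}+\frac{C\log N}{n}.$$
This is as small as we please. Each bad event shares variables with boundedly many others, so the local lemma [Erdős and Lovász 1975] applies. ∎

Fix this point, so that $A$ is an integer matrix. Choose $M\le N^C$, with no prime factor greater than $p_0$, that is divisible by the part of each value $D_{\Gamma,B}$ made of primes at most $p_0$. Choose a constant $h_0$ with $|E_e|\le N^{h_0}$ for all $e$.

### 7.3 Rounding

**Lemma 7.3.** *For a sufficiently large constant $C'$, put $\eta=N^{-C'\log n}$. Every integer vector within distance $\eta$ of the row space of $A$ belongs to that space.*

*Proof.* Let $u$ be an integer vector and $\lambda$ a real stress with $\|A^{\mathsf T}\lambda-u\|\le\eta$. We maintain a set $X$ of *undecided* rows. For every other row we maintain a rational number $\lambda^*_e$ with
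$$|\lambda_e-\lambda^*_e|\le\eta N^{Cs},\qquad M^sd_e\lambda^*_e\in\mathbb Z,\tag{11}$$
where $d_e\le N^h$ is a positive integer whose prime factors all exceed $p_0$. Initially all rows are undecided, $s=0$ and $h=h_0$.

The value of $s$ will remain $O(\log n)$ and $h$ will remain bounded, with constants independent of $C'$. Consider an atom that meets no undecided row. Its entries of $A^{\mathsf T}\lambda^*-u$ have denominators at most $N^{O(\log n)}$ and absolute values at most $\eta N^{O(\log n)}$. For large $C'$ they are zero. Hence:

**(E)** *The equality $A^{\mathsf T}\lambda^*=u$ holds exactly at every atom that meets no undecided row.*

We use two operations.

*Peeling.* Take the narrow sets $\Gamma\subseteq X$ given by (N), and apply Corollary 6.3 with $B=\partial_X\Gamma$. For one row $e$ of each $\Gamma$, this expresses $D_{\Gamma,B}\lambda_e$ as an integer combination of boundedly many entries of $A^{\mathsf T}\lambda$ and values of $\lambda$ on decided rows. The coefficients are at most $N^C$. Define $\lambda^*_e$ by substituting $u$ and $\lambda^*$ in this identity, and declare $e$ decided.

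This multiplies $|X|$ by at most $1-1/(2r_0)$. Condition (11) persists with $s+1$ in place of $s$ and $C(h+1)$ in place of $h$.

*Cleaning.* For a prime $p>p_0$, let $\lambda^{(p)}$ be the $p$-primary part of $\lambda^*$ in $\mathbb Q/\mathbb Z$. By (E), it is balanced at every atom that meets no undecided row.

Let $Y$ be the set of rows within distance $R+2$ of $X$. Let $Z$ be the union, over all $p>p_0$, of those connected components of the support of $\lambda^{(p)}$ that have more than $R$ rows.

Take $e\in Z\setminus Y$, lying in such a component $S$ for the prime $p$. If $\Gamma$ is narrow in $S$ and lies within distance $R$ of $e$, then by Corollary 6.3 the integer $D_{\Gamma,\partial_S\Gamma}$ annihilates a nonzero value of $\lambda^{(p)}$. It is therefore divisible by $p$. By Lemma 7.2, there are no two such sets without a common atom.

So every row of $Z\setminus Y$ is $R$-expanding in the planar graph $Z$. Lemma 7.1 gives $|Z|\le2|Y|$. Hence $|Y\cup Z|\le C_1|X|$, where the constant $C_1$ does not depend on $s$ or $h$.

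Now let $e\notin Y\cup Z$. For each $p>p_0$ with $\lambda^{(p)}_e\ne0$, restrict $\lambda^{(p)}$ to the component of $e$. This restriction is balanced everywhere and is supported within distance $R$ of $e$. By Cramer's rule it is annihilated by $E_e$. We may therefore take $d_e\le|E_e|\le N^{h_0}$.

Replacing $X$ by $Y\cup Z$ thus resets $h$ to $h_0$, and multiplies $|X|$ by at most $C_1$.

*Iteration.* Choose a constant $k$ with $C_1(1-1/(2r_0))^k\le1/2$. A round consists of $k$ peelings followed by one cleaning. It at least halves $|X|$ and increases $s$ by $k$, while $h$ stays bounded throughout. After $O(\log n)$ rounds the set $X$ is empty, and (E) gives $A^{\mathsf T}\lambda^*=u$. ∎

*Proof of Theorem 3.2.* The integer solutions of (2) form a lattice of full rank in $\ker A$. Its dual lattice is the orthogonal projection of the integer vectors onto $\ker A$. By Lemma 7.3, every nonzero vector of the dual has length at least $\eta$.

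By the transference theorem [Banaszczyk 1993], the covering radius of a lattice of rank $d$, multiplied by the shortest nonzero length in its dual, is at most $d$. Since $d=O(n)$, the covering radius is at most $N^{C\log n}$. ∎
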